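\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sd{\mathbb{S}^{d-1}}
\def\e{\varepsilon}
\def\D{\mathcal{D}}
\def\K{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\begin{document}

\title{Weak mixing of billiards in polygons and polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every polyhedron, in every dimension, we find the ergodic components of the billiard flow and their eigenvalues. Almost every component is weakly mixing if and only if the group generated by the reflections in the facets has no discrete irreducible factor. In particular the billiard flow in every irrational polygon is weakly mixing. Under a Diophantine condition we prove a logarithmic rate of weak mixing. It holds, for example, in almost every direction on almost every polygon with at least six sides, all vertical or horizontal.
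\end{abstract}
\maketitle

\section{Introduction}
The reflections in the sides of a polygon act on the circle of directions, and the polygon is rational when they generate a finite group. The phase space of the billiard flow then splits into invariant surfaces. Kerckhoff, Masur and Smillie showed that the flow is uniquely ergodic on almost all of them \cite{KMS}. For an irrational polygon one studies instead the flow on the whole phase space. In both cases it is natural to ask for weak mixing.

The first results concerned VH-tables, whose sides are vertical or horizontal. Gutkin and Katok proved weak mixing in a given direction for a dense $G_\delta$ set of them \cite{GK}. M\'alaga Sabogal and Troubetzkoy found, for each combinatorics with at least six sides, a dense $G_\delta$ set of VH-tables which are weakly mixing in almost every direction \cite{MST}. Avila and Forni treated typical translation surfaces \cite{AF}, and Avila and Delecroix treated non-arithmetic Veech surfaces \cite{AD}. Arana-Herrera, Chaika and Forni then used measure rigidity in moduli space to decide exactly which rational polygons are weakly mixing in almost every direction \cite{ACF}. These theorems are qualitative. Polynomial rates are known for typical translation surfaces \cite{BS,F}, but the surfaces which come from billiards form a null set.

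On the whole phase space, Chaika and Forni proved weak mixing for a dense $G_\delta$ set of polygons \cite{CF}. Two recent preprints of OpenAI prove ergodicity and weak mixing for every triangle with an irrational angle \cite{O1,O2}. In dimension three there are ergodicity results for right prisms \cite{BCY,ABHH}.

In this article we settle the question for all polyhedra in all dimensions, rational or not, and we add a rate. The classification contains the billiard theorems of \cite{ACF,O1,O2}, and its proof uses no Teichm\"uller dynamics. To our knowledge the rate is new both for VH-tables and for irrational polygons.

Two ingredients are taken from \cite{O1}. One is an energy identity which telescopes over angular Fourier modes, and which builds on the work of Forni and Moll \cite{FM}. The other is smoothing over long thin rectangles of small fixed area. These tools are not special to triangles, and our qualitative result for irrational polygons should be viewed as an extension of \cite{O1,O2}. We add three things. First, we replace the weak limits of \cite{O1} by an average over many almost orthogonal scales, which gives an effective estimate. Second, we apply this estimate to the product of the billiard with itself, so that the eigenvalue is allowed to depend on the direction. Third, we separate the two factors of the product by a commutator argument, which reduces the problem to the density of a group of isometries.

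\section{Definitions and main results}
Let $d\ge2$. A \emph{table} is a compact polyhedron $P\subset\R^d$ which is the closure of its interior and has connected interior. It need not be convex or simply connected. Let $H_1,\dots,H_m$ be the distinct hyperplanes spanned by its facets, let $\rho_i$ be the reflection in $H_i$, and let $\sigma_i$ be the linear part of $\rho_i$. We write $\Gamma$ for the group generated by the $\rho_i$, and $G\subset O(d)$ for the closure of the group generated by the $\sigma_i$. Thus $\Gamma$ is a subgroup of $E:=\R^d\rtimes G$, where $(y,g)$ stands for the isometry $x\mapsto gx+y$.

The billiard flow is defined almost everywhere on $P\times\Sd$. For $v\in\Sd$ it preserves $P\times Gv$ and the probability measure $\mu_v$ which is the product of normalized volume and the $G$-invariant measure on $Gv$. We call this restriction $\phi^v_t$ the \emph{billiard flow in the direction $v$}. For a rational polygon these are the usual directional flows. If $G=O(d)$, each of them is the whole billiard flow. A number $\lambda$ is an \emph{eigenvalue} if $f\circ\phi^v_t=e^{i\lambda t}f$ for some nonzero $f\in L^2(\mu_v)$ and all $t$. The flow is \emph{weakly mixing} if it is ergodic and has no nonzero eigenvalue.

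Join $i$ to $j$ when $H_i$ and $H_j$ are not perpendicular. The normals in each connected component of this graph span a subspace $V_\nu$. Since $P$ is bounded, $\R^d$ is the orthogonal sum of the $V_\nu$. Correspondingly $\Gamma=\prod\Gamma_\nu$ and $G=\prod G_\nu$, where $\Gamma_\nu$ and $G_\nu$ act on $V_\nu$. We call the $\Gamma_\nu$ the \emph{factors} of $\Gamma$. If $\Gamma_\nu$ is discrete, its translations form a lattice $\Lambda_\nu\subset V_\nu$ (Lemma \ref{group}). Put
$$\Lambda^*:=\bigoplus_{\Gamma_\nu\text{ discrete}}\{k\in V_\nu: k\cdot\Lambda_\nu\subset2\pi\Z\}.$$

\begin{theorem}\label{main}
Let $P$ be any table. For almost every $v$, the billiard flow in the direction $v$ is ergodic, and its eigenvalues are exactly the numbers $k\cdot v$ with $k\in\Lambda^*$. In particular, it is weakly mixing for almost every $v$ if and only if no factor of $\Gamma$ is discrete.
\end{theorem}

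\begin{corollary}\label{full}
For the billiard flow on $P\times\Sd$, ergodicity and weak mixing are equivalent. They hold if and only if $\Gamma$ has a single factor and $G$ is infinite. Thus a polygon, with or without holes, has a weakly mixing billiard flow if and only if two of its sides make an angle which is an irrational multiple of $\pi$.
\end{corollary}

The rate depends on how quickly $\Gamma$ fills $E$. We use the left invariant distance $|y-y'|+\|g-g'\|$ on $E$. For $L\ge2$ let $\ell(L)$ be the least integer $\ell\ge L$ such that every $(y,g)\in E$ with $|y|\le L$ is within $1/L$ of a word of length at most $\ell$ in the $\rho_i$. We call $P$ \emph{Diophantine} if $\ell(L)$ is finite and bounded by a polynomial in $L$. Let $\|f\|_\Lip$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$.

\begin{theorem}\label{rate}
If $P$ is Diophantine, there is $c>0$ such that for almost every $v$ there is $C_v$ with
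$$\frac1T\int_0^T\big|\ip{f\circ\phi^v_t}{f'}\big|^2\,dt\le \frac{C_v\,\|f\|_\Lip^2\,\|f'\|_2^2}{(\log T)^{c}}$$
for all $T\ge3$, all Lipschitz $f$ on $P\times Gv$ of mean zero, and all $f'\in L^2(\mu_v)$.
\end{theorem}

\begin{proposition}\label{examples}
The following tables are Diophantine.
\begin{enumerate}
\item Lebesgue almost every VH-table of given area and given combinatorics with at least six sides.
\item Every rational polygon for which the number of rotations in $G$ is not $2$, $3$, $4$ or $6$.
\item Every polygon two of whose sides make an angle $\alpha\pi$, with $\alpha$ irrational and not Liouville.
\item Every table of dimension $d\ge3$ for which $\Gamma$ has a single factor and $G$ is infinite.
\end{enumerate}
\end{proposition}

Section \ref{gen} shows that the word ``almost'' cannot be dropped from (1), even for weakly mixing tables.

\section{Proof of the averaging estimate}
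We normalize so that $P$ has volume one and contains $0$. The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on $P$. Inner products are linear in the first variable.

Let $N=P\times G$, with the product $\mu$ of Lebesgue measure and Haar probability measure. For $\xi\in\R^d$ define $\tau_\xi(x,g)$ as follows: move for unit time from $x$ with velocity $g\xi$, and replace $g$ by $\sigma_ig$ at each collision with a facet in $H_i$. At such a collision $(x,g)$ and $(x,\sigma_ig)$ are identified. For each $v$, the maps $\tau_{tv}$ form a measure preserving flow, defined almost everywhere, and $(x,g)\mapsto(x,gv)$ is a factor map onto $\phi_t^v$.

In this section $M=N\times N$. We let $\tau_\xi$ act diagonally on $M$, and we again write $\mu$ for the measure. On both $N$ and $M$ we put $U_\xi f=f\circ\tau_\xi^{-1}$.

The $\tau_\xi$ do not form an action of $\R^d$, because of the set $\Sigma=\bigcup_{i\ne j}H_i\cap H_j$, which has codimension two. Choose $A\ge1$ and $r_0>0$ so that, for $r\le r_0$, a ball of radius $3r$ whose center is at distance at least $Ar$ from $\Sigma$ meets at most one $H_i$. For $r\le r_0$ let $Z_r$ be the set of points of $M$ one of whose two positions is at distance less than $Ar$ from $\Sigma$. For $r>r_0$ let $Z_r=M$. Define $Z_r\subset N$ in the same way. On both spaces:
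\begin{enumerate}
\item[(S1)] $\mu(Z_r)\lesssim r^2$;
\item[(S2)] $\tau_a\tau_bp=\tau_{a+b}p$ whenever $p\notin Z_r$ and $|a|,|b|\le r$;
\item[(S3)] $\tau_\xi Z_r\subset Z_{r+|\xi|}$.
\end{enumerate}
Property (S2) follows by unfolding across the only hyperplane which is in reach.

For a unit vector $v$ and $L\ge r$, let $\Omega(v,L,r)$ be the set of $p$ such that $\tau_{sv}p\notin Z_r$ for all $|s|\le L$. If $p$ is not in this set, then $\tau_{jrv}p\in Z_{2r}$ for some integer $|j|\le L/r$. Hence
\begin{equation}\label{good}
\mu\big(M\setminus\Omega(v,L,r)\big)\lesssim Lr.
\end{equation}

Fix a smooth probability density $\chi_0$ supported in the unit ball of $\R^d$, and for $0<\delta\le1$ put $J_\delta=\int\delta^{-d}\chi_0(b/\delta)U_b\,db$. Then $J_\delta f\to f$ in $L^1$ as $\delta\to0$. For $|f|\le1$, $|\xi|\le1$ and $|a|\le\delta^2$ we have
\begin{equation}\label{J}
\|U_\xi J_\delta f-J_\delta U_\xi f\|_1\lesssim\delta,\qquad \|J_\delta U_af-J_\delta f\|_1\lesssim\delta.
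\end{equation}
Indeed, let $|b|\le\delta$. Cutting $\xi$ into steps of length at most $\delta$ and using (S2) shows that $\tau_\xi\tau_b=\tau_b\tau_\xi$ on $\Omega(\xi/|\xi|,1,\delta)$. So the first bound follows from \eqref{good}. For the second, $\|U_bU_af-U_{a+b}f\|_1\lesssim\delta^2$ by (S1) and (S2), and translation by $a$ changes the density defining $J_\delta$ by $O(|a|/\delta)$ in $L^1$.

The next proposition says that if we average over $v$ functions which are almost invariant in the direction $v$, the result is almost invariant in every direction. We write $dv$ for the uniform probability measure on $\Sd$.

\begin{proposition}\label{key}
Let $T\ge3$ and $\delta=(\log T)^{-1/7}$. Let $(h_v)$ be a measurable family of functions on $M$ such that, for almost every $v$,
$$|h_v|\le1\quad\text{and}\quad\|U_{tv}h_v-h_v\|_1\le2|t|/T\ \text{ for all }t.$$
Put $\bar h=\int h_v\,dv$. Then $\|U_\xi J_\delta\bar h-J_\delta\bar h\|_1\lesssim\delta$ for all $|\xi|\le1$.
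\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a plane.}
Write $\xi=|\xi|e_1$ with $|e_1|=1$. For a unit vector $e_2\perp e_1$ put
$$v=v(\theta)=\cos\theta\,e_1+\sin\theta\,e_2,\qquad v^\perp=-\sin\theta\,e_1+\cos\theta\,e_2.$$
The measure $dv$ is a constant multiple of the average over $e_2$ of the measures $|\sin\theta|^{d-2}d\theta$. So we may fix $e_2$, set $h(\cdot,\theta)=|\sin\theta|^{d-2}h_{v(\theta)}$, and prove the bound for $h_0=\frac1{2\pi}\int h\,d\theta$ in place of $\bar h$.

We work in $L^2(M\times\mathbb S^1)$, with normalized measure and norm $\|\cdot\|$. We write $u=\sum_ju_je^{ij\theta}$, and $\Pi_I$ for the orthogonal projection onto the modes $j\in I$.

\smallskip
\emph{Step 2: the energy identity.}
Let $\D$ be the space of $u\in L^2(M\times\mathbb S^1)$ which vanish on $Z_r\times\mathbb S^1$ for some $r>0$, and for which $a\mapsto U_au$ is a smooth $L^2$-valued map near the origin of the plane $\R e_1+\R e_2$. Let $\partial_1u,\partial_2u$ be its partial derivatives at $0$. By (S2), $U_aU_bu=U_{a+b}u$ for small $a,b$. Together with (S3) this shows that $\partial_1,\partial_2$ preserve $\D$ and commute. They are skew-symmetric, because each $s\mapsto U_{se_i}$ is a unitary group. Multiplication by $e^{\pm i\theta}$ and the projections $\Pi_I$ preserve $\D$ and commute with $\partial_1,\partial_2$.

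Put $\partial=\frac12(\partial_1-i\partial_2)$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$. The derivatives along $v$ and $v^\perp$ are
$$X=e^{i\theta}\partial+e^{-i\theta}\bar\partial,\qquad Y=i(e^{i\theta}\partial-e^{-i\theta}\bar\partial).$$
They are skew-symmetric, and
$$\|\nabla u\|^2:=\|\partial_1u\|^2+\|\partial_2u\|^2=\|Xu\|^2+\|Yu\|^2.$$
For $u,u'\in\D$ we have $\ip{\partial u_j}{\partial u'_j}=\ip{\bar\partial u_j}{\bar\partial u'_j}$, since both equal $-\ip{\partial\bar\partial u_j}{u'_j}$. Call this number $b_j(u,u')$, and let $B_j=b_{j-1}+b_j$. Each $B_j$ is a nonnegative Hermitian form, and
\begin{equation}\label{sumB}
\|\nabla u_j\|^2=4b_j(u,u),\qquad\sum_jB_j(u,u)=\tfrac12\|\nabla u\|^2.
\end{equation}
We have $(Xu)_j=\partial u_{j-1}+\bar\partial u_{j+1}$ and $(Yu)_j=i(\partial u_{j-1}-\bar\partial u_{j+1})$. Expanding the inner products gives
\begin{equation}\label{energy}
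(B_j-B_{j+1})(u,u')=\tfrac i2\Big(\ip{(Xu)_j}{(Yu')_j}-\ip{(Yu)_j}{(Xu')_j}\Big).
\end{equation}
Take $u'=u$ and sum from $j$ to infinity. This gives the first of the bounds
\begin{equation}\label{modes}
B_j(u,u)\le\|Xu\|\,\|Yu\|,\qquad\|(Yu)_j\|^2\le4\|Xu\|\,\|Yu\|.
\end{equation}
The second follows because $\|(Yu)_j\|^2\le2(b_{j-1}+b_{j+1})(u,u)$.

\smallskip
\emph{Step 3: smoothing at many scales.}
Put
$$K=\lceil\delta^{-6}\rceil,\qquad L_k=(2K^2)^k,\qquad\e_k=\delta/L_k\qquad(1\le k\le K).$$
Then $\e_k\le\delta^2$. Since $K\log(2K^2)=o(\log T)$, we also have $L_K/T\lesssim\delta$. Let $\chi$ be a smooth probability density supported in $(-1,1)$, and let $\chi_r(s)=\chi(s/r)/r$. With $\Omega_k=\Omega(v,L_k,2\e_k)$, which depends on $\theta$, define
$$u^k(\cdot,\theta)=\iint\chi_{L_k}(s)\chi_{\e_k}(t)\,U_{tv^\perp}U_{sv}\big(1_{\Omega_k}h(\cdot,\theta)\big)\,ds\,dt.$$
Then $|u^k|\le1$, and $u^k$ vanishes on $Z_{\e_k}\times\mathbb S^1$ by (S3).

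Let $p\in\Omega_k$, $|s|\le L_k$, $|t|\le\e_k$, and let $a=s'v+t'v^\perp$ with $|a|\le\e_k$. Applying (S2) at the point $\tau_{sv}p$ gives
$$\tau_a\tau_{tv^\perp}\tau_{sv}p=\tau_{(t+t')v^\perp}\tau_{(s+s')v}p.$$
So $U_au^k$ is given by the same integral as $u^k$, with the kernel $\chi_{L_k}(s-s')\chi_{\e_k}(t-t')$. Therefore $u^k\in\D$, and differentiating the kernel gives
$$\|Xu^k\|\lesssim L_k^{-1},\qquad\|Yu^k\|\lesssim L_k/\delta,\qquad\|\nabla Xu^k\|\lesssim\delta^{-1}.$$
By \eqref{sumB} and \eqref{modes}, for all $j$,
\begin{equation}\label{uk}
B_j(u^k,u^k)\lesssim\delta^{-1},\quad\|(Yu^k)_j\|\lesssim\delta^{-1/2},\quad\sum_nB_n(u^k,u^k)\lesssim(L_k/\delta)^2.
\end{equation}

\smallskip
\emph{Step 4: different scales are almost orthogonal for $B_0$.}
Let $m_k=(L_k/K)^2$. By the last bound in \eqref{uk} there is an integer $n_k$ between $(KL_k)^2$ and $2(KL_k)^2$ with $B_{n_k}(u^k,u^k)\lesssim(K\delta)^{-2}$. As $m_{k+1}=4(KL_k)^2$, the intervals $I_k=[m_k-1,n_k]$ are disjoint.

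Let $k<l$. Summing \eqref{energy} over $0\le j<n_k$, we get
\begin{align*}
|B_0(u^k,u^l)|\le{}&|B_{n_k}(u^k,u^l)|+\|Yu^k\|\,\|Xu^l\|\\
&+\big|\ip{\Pi_{[0,m_k)}Xu^k}{Yu^l}\big|+\big|\ip{\Pi_{[m_k,n_k)}Xu^k}{Yu^l}\big|.
\end{align*}
The first term is $\lesssim K^{-1}\delta^{-3/2}$, by the Cauchy--Schwarz inequality for $B_{n_k}$. The second is $\lesssim L_k/(\delta L_l)\le K^{-2}\delta^{-1}$. By \eqref{uk} the third is $\lesssim L_k^{-1}(m_k/\delta)^{1/2}=K^{-1}\delta^{-1/2}$. In the fourth we move $Y$ to the left. The function $Y\Pi_{[m_k,n_k)}Xu^k$ has its modes in $I_k$, and its norm is at most $\|\nabla Xu^k\|\lesssim\delta^{-1}$. Hence
$$|B_0(u^k,u^l)|\lesssim K^{-1}\delta^{-3/2}+\delta^{-1}\|\Pi_{I_k}u^l\|.$$
The $I_k$ are disjoint and $\|u^l\|\le1$, so $\sum_k\|\Pi_{I_k}u^l\|\le K^{1/2}$. Thus $\bar u=\frac1K\sum_ku^k$ satisfies
$$B_0(\bar u,\bar u)\lesssim K^{-1}\delta^{-1}+K^{-1}\delta^{-3/2}+K^{-1/2}\delta^{-1}\lesssim\delta^2.$$
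By \eqref{sumB}, its zeroth Fourier coefficient satisfies
\begin{equation}\label{ubar}
\|U_\xi\bar u_0-\bar u_0\|_1\le\|\partial_1\bar u_0\|\lesssim\delta.
\end{equation}

\smallskip
\emph{Step 5: comparison with $h_0$.}
By \eqref{good} and the hypothesis on $h_v$, for almost every $\theta$,
$$\Big\|u^k(\cdot,\theta)-\int\chi_{\e_k}(t)\,U_{tv^\perp}h(\cdot,\theta)\,dt\Big\|_1\lesssim L_k\e_k+L_k/T\lesssim\delta.$$
Apply $J_\delta$, use the second bound in \eqref{J}, and average over $\theta$ and $k$. This gives $\|J_\delta\bar u_0-J_\delta h_0\|_1\lesssim\delta$. The first bound in \eqref{J} and \eqref{ubar} give $\|U_\xi J_\delta\bar u_0-J_\delta\bar u_0\|_1\lesssim\delta$. The proposition follows.
\end{proof}

\section{Proof of weak mixing}
We use two facts about reflection groups. A discrete group generated by reflections of a Euclidean space has a finite group of linear parts \cite[Ch.~V, \S3]{B}. If the closure of a subgroup of $O(V)$ generated by reflections is infinite and irreducible, then it equals $O(V)$ \cite{EP}.

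\begin{lemma}\label{group}
Each $G_\nu$ is irreducible, and $\Gamma_\nu$ has no fixed point in $V_\nu$. If $\Gamma_\nu$ is discrete, then $G_\nu$ is finite and the translations in $\Gamma_\nu$ form a lattice. Otherwise $\Gamma_\nu$ is dense in $V_\nu\rtimes G_\nu$.
\end{lemma}

\begin{proof}
A subspace invariant under $\sigma_i$ either contains the normal of $H_i$ or is orthogonal to it. This gives irreducibility. If $\Gamma_\nu$ fixed a point $o$, then $P$ would be invariant under the dilations of $V_\nu$ centered at $o$, and so would be unbounded. In particular $\Gamma_\nu$ is infinite.

Suppose that $\Gamma_\nu$ is discrete. Then $G_\nu$ is finite, so the translations in $\Gamma_\nu$ form a nonzero discrete $G_\nu$-invariant group. By irreducibility it is a lattice.

Otherwise the closure $S$ of $\Gamma_\nu$ has a nonzero Lie algebra $\mathfrak s$. The subspace $\mathfrak s\cap V_\nu$ is $G_\nu$-invariant. If it is $V_\nu$, then $S/V_\nu$ is closed and dense in $G_\nu$, and we are done. Suppose that it is zero. Then $\mathfrak s$ projects injectively onto a nonzero $G_\nu$-invariant subspace of the Lie algebra of $G_\nu$. So $G_\nu$ is infinite, hence equal to $O(V_\nu)$. This group acts irreducibly on $\mathfrak{so}(V_\nu)$, so $\mathfrak s\cong\mathfrak{so}(V_\nu)$. The identity component $S^\circ$ therefore has a fixed point: in dimension two it consists of the rotations about a point, and in higher dimension it is compact by Weyl's theorem. The fixed point is unique, because the linear part of $S^\circ$ is $SO(V_\nu)$. Since $\Gamma_\nu$ normalizes $S^\circ$, it fixes this point, a contradiction.
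\end{proof}

For a bounded function $u$ on $N$ we measure the failure of the group law by
$$\Delta(u,R)=\sup_{|a|,|b|\le R}\|U_aU_bu-U_{a+b}u\|_1.$$
The next lemma separates the two factors of $N\times N$. The point is that a small loop rarely encloses a singularity in both factors at once.

\begin{lemma}\label{separate}
Let $|w|\le1$ on $N\times N$, and suppose that $\|U_\xi w-w\|_1\le\delta$ for all $|\xi|\le1$. Let $|f|\le1$ on $N$, and put $u=\int w(\cdot,p')f(p')\,d\mu(p')$. Then $\Delta(u,R)\lesssim R^3\delta^{2/5}$ for all $R\ge1$.
\end{lemma}

\begin{proof}
We may assume $0<\delta\le1$. Let $|a|,|b|\le R$, $n=\lceil R\delta^{-1/5}\rceil$ and $r=R/n$. Consider the maps $\alpha=\tau_{a/n}$, $\beta=\tau_{b/n}$ and $\gamma=\tau_{(a+b)/n}$ of $N$. Outside $Z_r$ we have $\alpha\beta=\beta\alpha=\gamma$. The word $\gamma^n=\tau_{a+b}$ can be changed into $\alpha^n\beta^n=\tau_a\tau_b$ in at most $n^2$ steps, each of which replaces a subword $\gamma$ or $\beta\alpha$ by $\alpha\beta$.

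Let $W,W'$ be two consecutive words, and let $\Psi=W'^{-1}W$. This map is the identity outside a set $D$ with $\mu(D)=\mu(Z_r)\lesssim r^2$. It is also a product of at most $8n$ maps $\tau_\xi$ with $|\xi|\le1$, so
$$\|w\circ(\Psi\times\Psi)-w\|_1\le8n\delta.$$
Now $\Psi\times\id$ agrees with $\Psi\times\Psi$ on $N\times D^c$, and with the identity on $D^c\times N$. What is left is $D\times D$. Hence
\begin{align*}
\|u\circ W^{-1}-u\circ W'^{-1}\|_1&=\|u\circ\Psi-u\|_1\\
&\le\|w\circ(\Psi\times\id)-w\|_1\lesssim n\delta+r^4.
\end{align*}
Summing over the steps gives the bound $n^3\delta+R^4n^{-2}\lesssim R^3\delta^{2/5}$.
\end{proof}

We regard $N=P\times G$ as a subset of $E$, with its Haar measure $dy\,dg$. The group $\Gamma$ acts on $E$ by left multiplication, so that $\rho_i(y,g)=(\rho_iy,\sigma_ig)$. Let $E_R=\{(y,g)\in E:|y|\le R\}$.

\begin{lemma}\label{develop}
There is $R_0$, depending only on $P$, with the following property. For every $u$ on $N$ with $|u|\le1$ there is a function $\tilde u$ on $E$ with $|\tilde u|\le1$ such that, for all $R\ge R_0$,
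$$\|\tilde u-u\|_{L^1(N)}+\sum_i\|\tilde u\circ\rho_i-\tilde u\|_{L^1(E_R)}\lesssim R^d\Delta(u,3R).$$
\end{lemma}

\begin{proof}
For $x\in P$ we unfold $u$ along the trajectories which start at $x$:
$$\tilde u_x(y,g)=u\big(\tau_{g^{-1}(y-x)}(x,g)\big).$$
For an open set $D\subset P$ let $\tilde u_D$ be the average of $\tilde u_x$ over $x\in D$.

Let $a=g^{-1}(z-x)$ and $b=g^{-1}(y-z)$, and suppose that $\tau_a(x,g)=\gamma(z,g)$ for some $\gamma\in\Gamma$. Then
$$\tilde u_x(y,g)=u(\tau_{a+b}(x,g)),\qquad\tilde u_{\gamma z}(\gamma(y,g))=u(\tau_b\tau_a(x,g)).$$
For fixed $(x,g)$ the change of variables $(z,y)\mapsto(a,b)$ preserves volume. Let $D,D'$ be bounded open sets such that $\tau_a(x,g)=\gamma(z,g)$, with one and the same $\gamma$, for all $x\in D$, $z\in D'$ and $g\in G$. Integrating over $x,z,y,g$ gives, for large $R$,
\begin{equation}\label{compare}
\|\tilde u_D-\tilde u_{\gamma D'}\circ\gamma\|_{L^1(E_{2R})}\le C_{D,D'}\,R^d\Delta(u,3R).
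\end{equation}

We use \eqref{compare} for finitely many pairs. The hyperplanes $H_i$ cut $P$ into convex open cells. With $\gamma=\id$ we may take a cell and any open subset of it. We may also take the two halves of a small ball centered at a generic point of a common facet of two cells. Since the interior of $P$ is connected, any two cells are joined by a chain of such pairs. Let $\tilde u=\tilde u_{D_0}$ for one cell $D_0$. Then $\|\tilde u-\tilde u_D\|_{L^1(E_{2R})}\lesssim R^d\Delta(u,3R)$ for every cell $D$. By convexity $\tilde u_D=u$ on $D\times G$, which bounds the first term in the lemma.

Finally take a small ball centered at a generic point of a facet of $P$ in $H_i$. Let $D$ be the half which lies in $P$, and let $D'=\rho_iD$. Then \eqref{compare} holds with $\gamma=\rho_i$ and compares $\tilde u_D$ with $\tilde u_D\circ\rho_i$. It also compares $\tilde u_D$ with the average over the cell containing $D$, and hence with $\tilde u$. As $\rho_iE_R\subset E_{2R}$ for large $R$, this bounds the remaining terms.
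\end{proof}

For a function $F$ on $N\times N$ put $A^v_TF=\frac1T\int_0^TF\circ\tau_{tv}\,dt$. If $f$ is real, then for every $f'\in L^2(N)$,
\begin{equation}\label{square}
\frac1T\int_0^T|\ip{f\circ\tau_{tv}}{f'}|^2dt=\ip{A_T^v(f\otimes f)}{f'\otimes\overline{f'}}\le\|A^v_T(f\otimes f)\|_2\,\|f'\|_2^2.
\end{equation}

\begin{proofof}{Theorem \ref{main}}
Let $\mathbb T$ be the product of the tori $V_\nu/\Lambda_\nu$ over the discrete factors; it is a point if there are none. Define $\varpi:E\to\mathbb T$ by $\varpi(x,g)=(\gamma_\nu^{-1}x_\nu)_\nu$, where $\gamma_\nu\in\Gamma_\nu$ is any element with linear part $g_\nu$. By Lemma \ref{group} the fibers of $\varpi$ are the orbits of the closure $\overline\Gamma$ of $\Gamma$.

For $k\in\Lambda^*$ let $e_k=\exp(ik\cdot\varpi)$. This function is unchanged at collisions, so on $N$ it satisfies $e_k\circ\tau_{tv}=e^{itk\cdot v}e_k$. The $e_k$ span a dense subspace of the space $\K$ of those functions in $L^2(N)$ which factor through $\varpi$.

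Let $f$ be real with $|f|\le1$ and $f\perp\K$. Let $h_v=\lim_{T\to\infty} A_T^v(f\otimes f)$ be the projection of $f\otimes f$ onto the functions invariant under the flow $\tau_{tv}$. Proposition \ref{key} applies to this family for every $T$. Letting $T\to\infty$, we get $U_\xi\bar h=\bar h$ for all $|\xi|\le1$. By Lemma \ref{separate}, the function $u=\int\bar h(\cdot,p')f(p')\,d\mu(p')$ satisfies $\Delta(u,R)=0$ for all $R$. By Lemma \ref{develop} it extends to a bounded $\Gamma$-invariant function on $E$. Translation is continuous in $L^1_{\rm loc}(E)$, so the extension is $\overline\Gamma$-invariant. Hence $u\in\K$, and
$$\int\|h_v\|_2^2\,dv=\ip{\bar h}{f\otimes f}=\ip{u}{f}=0.$$
By \eqref{square}, for almost every $v$ the function $f$ is orthogonal to all eigenfunctions of $\tau_{tv}$.

The orthogonal projection onto $\K$ is a conditional expectation, so countably many such $f$ span a dense subspace of $\K^\perp$. Thus, for almost every $v$, all eigenfunctions of $\tau_{tv}$ lie in $\K$. For almost every $v$ the numbers $k\cdot v$, $k\in\Lambda^*$, are distinct, and the eigenfunctions are then exactly the multiples of the $e_k$. In particular the flow $\tau_{tv}$ is ergodic. So its factor $\phi^v_t$ is ergodic and has no eigenvalues other than the $k\cdot v$.

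Conversely, for almost every $v$, each component $v_\nu$ with $\Gamma_\nu$ discrete has trivial stabilizer in the finite group $G_\nu$. Then $gv$ determines these $g_\nu$, and every $e_k$ descends to an eigenfunction on $P\times Gv$.
\end{proofof}

\begin{proofof}{Corollary \ref{full}}
If there are several factors, or if $G$ is finite, there is a nonconstant continuous $G$-invariant function on $\Sd$, and the flow is not ergodic. Otherwise $G=O(d)$ by \cite{EP}, and $\Gamma$ is not discrete. Then $Gv=\Sd$ for all $v$, and Theorem \ref{main} gives weak mixing. For a polygon, $G$ is infinite exactly when two sides make an irrational angle, and in that case there is a single factor.
\end{proofof}

\section{Proof of the rate of weak mixing}
\begin{proofof}{Theorem \ref{rate}}
Let $f$ be a real function on $N$ of mean zero with $\|f\|_\Lip\le1$, and let $F=f\otimes f$. We first show that for $L\ge2$ and $T\ge3$,
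\begin{equation}\label{effective}
\int\|A_T^vF\|_2^2\,dv\lesssim\frac1L+\frac{\ell(L)^{d+4}}{(\log T)^{2/35}}.
\end{equation}

Write $\ell=\ell(L)$ and $\delta=(\log T)^{-1/7}$. Apply Proposition \ref{key} to $h_v=(A^v_T)^*A^v_TF$. Put $w=J_\delta\bar h$ and $u=\int w(\cdot,p')f(p')\,d\mu(p')$. Outside a set of measure $O(|b|)$ the map $\tau_b$ involves no collision, so $\|U_bF-F\|_1\lesssim|b|$. Therefore the left side of \eqref{effective} equals
$$\ip{\bar h}{F}=\ip wF+O(\delta)=\ip uf+O(\delta).$$

Choose $R\ge R_0$, with $R\lesssim\ell$, so that $E_R$ contains the image of $N$ under every word of length at most $\ell$. By Lemmas \ref{separate} and \ref{develop}, the norms $\|\tilde u-u\|_{L^1(N)}$ and $\|\tilde u\circ\rho_i-\tilde u\|_{L^1(E_R)}$ are $\lesssim\ell^{d+3}\delta^{2/5}$. Extend $f$ by zero to $E$, and put $f^\eta=f\circ\eta^{-1}$ for $\eta\in E$. For a word $\gamma$ of length at most $\ell$, removing one letter at a time gives
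$$|\ip uf-\ip{\tilde u}{f^\gamma}|\lesssim\ell^{d+4}\delta^{2/5}.$$
Every $\eta\in E_L$ is within $1/L$ of such a word $\gamma$, and then $\|f^\eta-f^\gamma\|_1=\|f^{\gamma^{-1}\eta}-f\|_1\lesssim1/L$. So the average $\bar f$ of $f^\eta$ over $\eta\in E_L$ satisfies
$$|\ip uf|\lesssim\|\bar f\|_1+1/L+\ell^{d+4}\delta^{2/5}.$$
Since $f$ has mean zero, $\bar f(y,g)$ vanishes unless $\big||y|-L\big|\le\operatorname{diam}P$. Also $|\bar f|\lesssim L^{-d}$. Hence $\|\bar f\|_1\lesssim1/L$, and \eqref{effective} follows.

As $P$ is Diophantine, taking for $L$ a small power of $\log T$ bounds \eqref{effective} by $O((\log T)^{-4c_0})$ for some $c_0>0$. Consider the seminorm
$$q_T^v(f)=\sup_{\|f'\|_2\le1}\Big(\frac1T\int_0^T|\ip{f\circ\tau_{tv}}{f'}|^2dt\Big)^{1/2}\le\|f\|_2.$$
By \eqref{square}, $\int q^v_T(f)\,dv\lesssim(\log T)^{-c_0}\|f\|_\Lip$ for every Lipschitz $f$ of mean zero.

Let $Q_T(v)$ be the supremum of $q^v_T(f)$ over all $f$ of mean zero with $\|f\|_\Lip\le1$. For $0<r<1$ take a partition of unity $(\psi_j)$ on $N$ with $O(r^{-\dim N})$ elements, whose supports have diameter at most $r$, and with $\|\psi_j\|_\Lip\lesssim1/r$. Each such $f$ is uniformly within $O(r)$ of a combination of the functions $\psi_j-\int\psi_j$ with coefficients of modulus at most one. Hence
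$$\int Q_T(v)\,dv\lesssim r+r^{-1-\dim N}(\log T)^{-c_0}.$$
A suitable choice of $r$ makes this $\lesssim(\log T)^{-c}$ for some $c>0$.

With $T_n=\exp(2^n)$, it follows that $\sum_n2^{nc/2}Q_{T_n}(v)<\infty$ for almost every $v$. Covering $[0,T]$ by intervals of length $T_n$ shows that $Q_T(v)^2\le2Q_{T_n}(v)^2$ for $T\ge T_n$. Thus $Q_T(v)^2\le C_v(\log T)^{-c}$ for all $T\ge3$. Finally, pulling functions back from $P\times Gv$ to $N$ preserves correlations and does not increase Lipschitz norms.
\end{proofof}

\begin{proofof}{Proposition \ref{examples}}
Here ``short'' means bounded by a polynomial in $L$. Let $\omega$ be irrational and not Liouville. By Dirichlet's theorem there are integers $p$ and $1\le q\le L$ with $|q\omega-p|\le1/L$, and $1/|q\omega-p|$ is short. Taking multiples, we see that every point of $[-L,L]$ is within $1/L$ of $m\omega+n$ for some short integers $m,n$.

(1) The group $G$ is finite. If $x_1,x_2,x_3$ are the abscissas of three vertical sides, then $\Gamma$ contains the horizontal translations by $2(x_2-x_1)$ and $2(x_3-x_1)$. For almost every table their ratio is irrational and not Liouville, and the same holds for the horizontal sides. These conditions are invariant under scaling, so they also hold for almost every table of given area.

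(2), (3) Identify the plane with $\mathbb C$. Let $\varrho\in\Gamma$ be a rotation with linear part $\zeta$. In case (2) we take $\zeta=e^{2\pi i/q}$, where $q\ge2$ is the number of rotations in $G$. In case (3) we take $\zeta=e^{2\pi i\alpha}$. Since $\Gamma$ has no fixed point, some conjugate of $\varrho$ has a different center, and its commutator with $\varrho$ is a translation by some $z\ne0$. The translation by $\zeta^jz$ is a word of length $O(1+|j|)$.

In case (2), $G$ is finite and $\omega=\zeta+\zeta^{-1}$ is an algebraic irrational, hence not Liouville. It suffices to use the translations by $z$, $\omega z$, $\zeta z$ and $\omega\zeta z$.

In case (3), choose $1\le j\le L$ so that $z'=(\zeta^j-1)z$ has $|z'|\lesssim1/L$ and $1/|z'|$ is short. The vectors $z'$ and $\zeta z'$ span a lattice of mesh $O(1/L)$, whose points of modulus $O(L)$ are given by short words. Moreover the elements $\varrho^m$ and $\varrho^m\rho_1$ with $m$ short have bounded translation parts, and their linear parts are $1/L$-dense in $O(2)$.

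(4) By Lemma \ref{group} and \cite{EP}, $\Gamma$ is dense in the full isometry group of $\R^d$, whose Lie algebra is perfect because $d\ge3$. We use the Solovay--Kitaev argument (see \cite{DN}). Since the Lie algebra is perfect, an element within $r$ of the identity is within $O(r^{3/2})$ of a product of boundedly many commutators of elements within $O(r^{1/2})$ of the identity. Moving these elements by $r$ moves the product by $O(r^{3/2})$. So if the words of length at most $n$ approximate every element of $E_1$ within a small $r$, then the words of length $O(n)$ do so within $O(r^{3/2})$. By iteration, precision $r$ is reached with length bounded by a power of $\log(1/r)$. An element of $E_L$ is a product of $O(L)$ elements of $E_1$, and it suffices to approximate each of them within a small multiple of $L^{-3}$.
\end{proofof}

\section{Generalizations and remarks}\label{gen}
The results apply to $n\ge2$ point masses $m_1,\dots,m_n$ which move in an interval and collide elastically with each other and with its ends. If $q_i$ are their positions, then in the coordinates $\sqrt{m_i}\,q_i$ this system is the billiard in a simplex, and $\Gamma$ has a single factor. By Corollary \ref{full} it is weakly mixing on each surface of positive energy if and only if $G$ is infinite. This is the case, for example, if $\arctan\sqrt{m_1/m_2}$ is an irrational multiple of $\pi$. For $n\ge3$ the rate of Theorem \ref{rate} then holds with no further condition on the masses.

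For VH-tables, Theorem \ref{rate} does need an arithmetic hypothesis. Suppose that for infinitely many integers $q$ the abscissas $x_i$ of all the vertical sides satisfy $\operatorname{dist}(qx_i,\Z)<\e_q:=\exp(-e^q)$. Such tables form a dense $G_\delta$ set in each combinatorics, so they include weakly mixing ones. Fix $v$ off the axes. Let $f_q$ be the function $\exp(\pm i\pi qx)$, where $x$ is the abscissa and the sign is that of the horizontal velocity. Its mean is $O(1/q)$ and its Lipschitz norm is $O_v(q)$. It rotates at constant speed along the flow, except for a jump of size $O(\e_q)$ at each collision with a vertical side. Hence $|\ip{f_q\circ\phi_t^v}{f_q}|\ge1-O(\e_q(1+t))$. Taking for $T$ a small multiple of $1/\e_q$ and letting $q\to\infty$ contradicts the bound of Theorem \ref{rate}, for every $c>0$. So the rate holds for almost every VH-table and fails for a topologically generic one.

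Proposition \ref{key} and Lemma \ref{separate} use the geometry only through (S1)--(S3). They therefore also hold when $N$ is a translation surface, or the frame bundle of a closed flat surface with cone points.

Two questions are left open. We do not know whether the logarithm in Theorem \ref{rate} can be replaced by a power of $T$. We also do not know whether the billiard flow in an irrational table is strongly mixing.

\end{document}
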